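\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\SH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Lt}{\otimes^{\mathrm{L}}}
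\newcommand{\Der}{\mathbf{D}}

\begin{document}

\title{Local cohomology and localization\\ for the hyperalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

Fix a field $k$ of characteristic $p>0$, a split connected reductive
$k$-group $G$, and a Borel subgroup $B$ containing a split maximal torus
$T$. We take the roots of $B$ to be negative, and write $\rho$ for half
the sum of the positive roots. Put $X=G/B$ and let $U=\Dist(G)$ be the
hyperalgebra. A weight $\lambda$ gives a line bundle
$\LL_\lambda=G\times^Bk_\lambda$, the sheaf $\D_\lambda$ of all
differential operators on it (divided powers included), and a
homomorphism
$$
U\longrightarrow\Gamma(X,\D_\lambda).
$$

In characteristic zero and for dominant $\lambda$, this map is onto,
$\Gamma$ is exact, and a $\D_\lambda$-module is determined by the
$U$-module of its global sections (\cite{BB}). In characteristic $p$,
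with $\lambda=0$, surjectivity fails for $SL_2$ (\cite{Smith}) and
exactness fails for $SL_5$ (\cite{KL}). This leaves the localization
problem for the hyperalgebra: can a $\D_\lambda$-module be recovered
from the action of $U$ on its derived global sections?

We show that it can. Let $\Der(\D_\lambda)$ and $\Der(U)$ be the
unbounded derived categories of quasi-coherent left $\D_\lambda$-modules
and of left $U$-modules. A point $x\in X$, closed or not, defines a Borel
subgroup $B_x$ over its residue field $k(x)$, and a Verma module
$$
V_x=(U\otimes k(x))\otimes_{\Dist(B_x)}k(x)_{\lambda+2\rho}.
$$
Let $\Der_\lambda(U)$ be the localizing subcategory generated by the
$V_x$, that is, the smallest full triangulated subcategory of $\Der(U)$
which contains them and is closed under direct sums.

\begin{theorem}\label{thm:main}
Let $\lambda$ be dominant. For every $\M\in\Der(\D_\lambda)$ the natural
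map
\begin{equation}\label{eq:counit}
\D_\lambda\Lt_U\RG(X,\M)\longrightarrow\M
\end{equation}
is an isomorphism, and $\RG$ is an equivalence
$\Der(\D_\lambda)\simeq\Der_\lambda(U)$.
\end{theorem}

There is no restriction on $p$, and $U$ is not divided by a central
character. In this form the theorem is false in characteristic zero,
where $\Ext^3_U(k,k)\neq0=\Ext^3_{\D}(\O,\O)$ for $SL_2$. For an
arbitrary weight we give a necessary and sufficient condition in terms
of local cohomology along Bruhat cells. It holds for every regular weight
of $SL_3$, but it fails for a regular weight of $GL_4$ when $p$ is odd.

Haastert (\cite{Haastert}) proved that $\D$-modules on $X$ are generated
by their global sections, and that projective spaces and $SL_3/B$ are
$\D$-affine. See \cite{Raczka} for later results on $\D$-affinity. These
concern modules over $\Gamma(X,\D)$ rather than over $U$. The derived
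localization theorem of Bezrukavnikov, Mirkovi\'c and Rumynin
(\cite{BMR}) treats the enveloping algebra and operators without divided
powers, for $p$ larger than the Coxeter number. The arithmetic
localization theorem (see \cite{HS}) requires $p$ to be inverted. To our
knowledge Theorem \ref{thm:main} is new even for $SL_2$.

\section{Local cohomology of Bruhat cells}\label{sec:lc}

From now on $\lambda$ is any weight. We abbreviate $\D=\D_\lambda$,
$\LL=\LL_\lambda$ and $\nu=\lambda+2\rho$. Let $N$ and $N^+$ be the
unipotent radicals of $B$ and of the opposite Borel subgroup, $\Phi^+$
the positive roots and $W$ the Weyl group. As usual
$w\cdot\lambda=w(\lambda+\rho)-\rho$, and $\gamma\le\gamma'$ means
$\gamma'-\gamma\in\N\Phi^+$. The weight $\lambda$ is \emph{regular} if
$w\cdot\lambda\ne\lambda$ for all $w\neq1$.

The Bruhat cell $C_w=BwB/B$ is closed in the $T$-stable affine open set
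$Y_w=wN^+B/B$. If $c$ is its codimension, put
$$
M_w=H^c_{C_w}(Y_w,\LL).
$$
This is a $\Gamma(Y_w,\D)$-module and a rational $B$-module, and the two
resulting actions of $\Dist(B)$ agree (\cite{Kempf}, \S\S11--12). We
shall study the rational cohomology groups
$$
E^i_w=H^i(B,M_w\otimes k_{-\nu}).
$$

Let $o=C_1$ be the base point and $\delta=\D\otimes_\O k(o)$. In
coordinates one has $\partial^{(m)}x^{-1}=(-1)^mx^{-1-m}$. This
identifies $\Gamma(X,\delta)$ with $M_1$, the generator spanning the
socle, on which $B$ acts by $\nu$. On $Y_1\cong N^+$ one has
$\D=\Dist(N^+)\otimes\O$, so $M_1$ is free of rank one over $\Dist(N^+)$.
As $U=\Dist(N^+)\otimes\Dist(B)$, we find
$$
\RG(X,\delta)=U\otimes_{\Dist(B)}k_\nu=V_o .
$$
For $\M=\delta$ the map \eqref{eq:counit} is therefore
\begin{equation}\label{eq:delta}
\D\Lt_{\Dist(B)}k_\nu\longrightarrow\delta .
\end{equation}
We postpone the proof of the next statement to \S\ref{sec:proof}.

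\begin{proposition}\label{prop:delta}
The map \eqref{eq:delta} is an isomorphism if and only if $E^*_w=0$ for
all $w\ne1$.
\end{proposition}

The groups $E^i_w$ are controlled by a familiar weight argument
(cf.~\cite{Jantzen}, II.4.10). Put $\Sigma_w=\Phi^+\cap w\Phi^+$. The
stabilizer of the point $wB$ in $B$ is $B_w=T\ltimes N_w$, where $N_w$
has roots $-\Sigma_w$. The normal space $\mathfrak s$ to $C_w$ at $wB$
has weights $\Sigma_w$, whose sum is $\rho+w\rho$. The annihilators of
the powers of the ideal of $C_w$ form an exhaustive filtration of $M_w$
by $B$-submodules, with quotients
$$
\operatorname{ind}_{B_w}^BF_m,\qquad
F_m=(S^m\mathfrak s^*)^*\otimes\det\mathfrak s\otimes k_{w\lambda}
\qquad(m\ge0).
$$
In particular every weight of $M_w$ is $\ge w\cdot\lambda+2\rho$.

Since $C_w=B/B_w$ is affine, induction is exact, and
$$
H^*(B,\operatorname{ind}_{B_w}^BF_m\otimes k_{-\nu})
=H^*(B_w,F_m\otimes k_{-\nu}).
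$$
The right side is computed by the weight zero part of the Hochschild
complex $k[N_w]^{\otimes\bullet}\otimes F_m\otimes k_{-\nu}$. The weights
of $k[N_w]$ lie in $\N\Sigma_w$, and only the constants have weight zero.
Each weight of $F_m\otimes k_{-\nu}$ is the sum of
$w\cdot\lambda-\lambda$ and $m$ elements of $\Sigma_w$. So the weight
zero can occur only if $\lambda-w\cdot\lambda\in\N\Sigma_w$. In that
case, applying $w^{-1}$, we also get
$w^{-1}\cdot\lambda-\lambda\in\N\Phi^+$. If $w\cdot\lambda=\lambda$, only
$m=0$ and the constants contribute. Rational cohomology commutes with
direct limits, so we have proved the following.

\begin{lemma}\label{lem:weights}
If $E^*_w\ne0$, then $w\cdot\lambda\le\lambda\le w^{-1}\cdot\lambda$. If
$w\cdot\lambda=\lambda$, then $E^0_w=k$ and $E^i_w=0$ for $i>0$.
\end{lemma}

\section{The localization theorem}\label{sec:loc}

The functor $\D\Lt_U-$ is left adjoint to $\RG$, with counit
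\eqref{eq:counit}. Both functors commute with direct sums, since $\RG$ is
computed by a finite \v Cech complex. Hence the objects on which the
counit is an isomorphism form a localizing subcategory.

The modules $\delta_x=\D\otimes_\O k(x)$, $x\in X$, generate $\Der(\D)$
as a localizing subcategory (cf.~\cite{Neeman} for commutative rings). To
see this, recall that a localizing subcategory is closed under filtered
unions of complexes. Truncating complexes and resolving modules, it is
enough to obtain $\D\otimes_\O\F$ for every coherent sheaf $\F$. The
functor $\D\otimes_\O-$ is exact, so we may suppose that $\F$ is a sheaf
on an integral closed subscheme, with generic point $x$. Then $\F_x$ is a
direct sum of copies of $k(x)$. The kernel and cokernel of $\F\to\F_x$
are unions of coherent sheaves with smaller support, and noetherian
induction applies.

Now let $K=k(x)$ and let $f:X_K\to X$ be the projection. Then
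$\delta_x=f_*\delta_{x'}$ for a $K$-rational point $x'$. We have
$\RG(X,f_*-)=\RG(X_K,-)$, and $\D\Lt_UA=f_*(\D_K\Lt_{U_K}A)$ for a
$U_K$-module $A$. Thus the counit at $\delta_x$ is the direct image of
the counit at $\delta_{x'}$. The group $G(K)$ is transitive on $X(K)$, so
the latter is a translate of the base change of \eqref{eq:delta} to $K$.
For the same reason $\RG(X,\delta_x)=V_x$.

It follows that the counit is an isomorphism everywhere as soon as it is
one at $\delta$. In that case $\RG$ is fully faithful, and its image is
the localizing subcategory generated by the $V_x$. Proposition
\ref{prop:delta} now gives our criterion.

\begin{theorem}\label{thm:crit}
The following conditions on $\lambda$ are equivalent.
\begin{enumerate}
\item[(a)] The map \eqref{eq:counit} is an isomorphism for every $\M$.
\item[(b)] $\RG$ is an equivalence $\Der(\D_\lambda)\simeq\Der_\lambda(U)$.
\item[(c)] $E^*_w=0$ for all $w\ne1$.
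\end{enumerate}
\end{theorem}

We then say that \emph{localization holds} for $\lambda$. By Lemma
\ref{lem:weights} it fails for singular $\lambda$, and it holds whenever
\begin{equation}\label{eq:cond}
w\cdot\lambda\le\lambda\le w^{-1}\cdot\lambda\quad\text{implies}\quad w=1.
\end{equation}
For dominant $\lambda$ and $w\neq1$ one has $w^{-1}\cdot\lambda<\lambda$.
This proves Theorem \ref{thm:main}.

Condition \eqref{eq:cond} holds in many other chambers. Following Gaetz
and Gao (\cite{GG}), call a regular $\lambda$ \emph{separable} if either
there are no roots, or there is a proper subset $I$ of the simple roots
such that $\lambda$ is separable for the subsystem $\Phi_I$ and the sign
of $\langle\lambda+\rho,\alpha^\vee\rangle$ is constant on
$\Phi^+\setminus\Phi_I$.

Let $h$ be a linear form equal to $0$ on $I$ and to $1$ on the other
simple roots. If the sign is positive, then $\lambda+\rho$ is
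$W_I$-conjugate to a strictly dominant vector, so
$h(y\cdot\lambda)<h(\lambda)$ for all $y\notin W_I$. If it is negative,
the opposite inequality holds. In both cases
$w\cdot\lambda\le\lambda\le w^{-1}\cdot\lambda$ forces $w\in W_I$, and
\eqref{eq:cond} follows by induction on the rank.

\begin{corollary}\label{cor:sep}
Localization holds for all separable weights. For $SL_2$ and $SL_3$ it
holds exactly for the regular weights.
\end{corollary}

Finally take $\lambda=0$, and let $\pi:X\to Z=G/Q$ be the projection to a
partial flag variety, with fibre $F$. As $\RG(F,\O)=k$, we have
$\RG(X,\pi^*\M)=\RG(Z,\M)$. Moreover $\pi^*:\Der(\D_Z)\to\Der(\D_X)$ is
fully faithful. Indeed, this can be checked over an affine open set $Z'$
with preimage $Z'\times F$, and on maps out of the generator $\D_{Z'}$.
The sheaf $\D_F$ is the union of the algebras
$\D_{F,r}=\mathcal{E}nd_{\O_{F^{(r)}}}(\O_F)$, where $F^{(r)}$ is the
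$r$-th Frobenius twist. Hence
$\O_F=\varinjlim\D_F\otimes_{\D_{F,r}}\O_F$, and Morita equivalence gives
$$
\RHom(\pi^*\D_{Z'},\pi^*\M)
=\mathrm{R}\!\varprojlim_r\,\Gamma(Z',\M)\otimes\RG(F^{(r)},\O)
=\Gamma(Z',\M).
$$
So $\RG(Z,-)$ is fully faithful. Evaluating its counit at $\D_Z$ and
applying $\RG$ gives the second assertion below. Its hypothesis holds for
projective spaces by \cite{Haastert}.

\begin{corollary}
The functor $\RG:\Der(\D_Z)\to\Der(U)$ is fully faithful. If
$H^i(Z,\D_Z)=0$ for $i>0$ and $A=\Gamma(Z,\D_Z)$, then $A\Lt_UA\cong A$.
In particular $U\to A$ is then an epimorphism of rings.
\end{corollary}

\section{A regular counterexample}\label{sec:ex}

The derived localization theorem of \cite{BMR} needs only a regularity
hypothesis on the weight. For the hyperalgebra regularity is not enough.

Let $p$ be odd, $G=GL_4$, and $B$ the upper triangular matrices, so that
the positive roots are $\varepsilon_j-\varepsilon_i$ with $i<j$. Take
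$$
\lambda=(p+1,\,-1,\,p,\,-2),
$$
and let $w$ send $1,2,3,4$ to $2,4,1,3$. Up to a central shift
$\lambda+\rho=(p+1,0,p+2,1)$, so $\lambda$ is regular. The set $\Sigma_w$
consists of
$$
\beta_1=\varepsilon_3-\varepsilon_1,\qquad
\beta_2=\varepsilon_3-\varepsilon_2,\qquad
\beta_3=\varepsilon_4-\varepsilon_2,
$$
and $\lambda-w\cdot\lambda=\beta_1+p\beta_2+\beta_3$.

The flags $g(z)B$, where
$$
g(z)=\begin{pmatrix}
0&0&1&0\\ 1&0&0&0\\ z_2&0&z_1&1\\ z_3&1&0&0
\end{pmatrix},
$$
form a $T$-stable slice $S\cong\mathbb A^3$ which meets $C_w$
transversally, and only at $z=0$. The function $z_j$ has weight
$-\beta_j$. As $T$ contracts $S$ to the origin, the map $B\times S\to X$
is smooth. Call its image $\Omega$. The sheaf $\SH^3_{C_w}(\LL)$ on
$\Omega$ has no higher cohomology, because $C_w$ is affine. By smooth
descent along $S\to[\Omega/B]$, the group $E_w^*$ is the cohomology of
the affine groupoid
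$$
\{(b,z,z')\in B\times S\times S\;;\;b\,g(z)B=g(z')B\}
$$
with coefficients in $H^3_{\{0\}}(S,\LL)\otimes k_{-\nu}$.

Let us determine this groupoid. For a point with values in any
$k$-algebra, write $b\,g(z)=g(z')\,b'$ with $b'\in B$. Let $t_i$ and
$d_i$ be the diagonal entries of $b$ and $b'$. Their products agree.
Multiplying $b$ on the left by $\tau\in T$ multiplies $(d_1,\dots,d_4)$
by $(\tau_2,\tau_4,\tau_1,\tau_3)$. The characters $\tau_1$,
$\tau_2/\tau_4$, $\tau_4/\tau_3$, $\tau_1/\tau_2$ form a basis of the
weight lattice, so a unique $\tau$ achieves
\begin{equation}\label{eq:norm}
t_1=1,\qquad (d_1,d_2,d_3,d_4)=(t_4,t_3,t_2,t_1).
\end{equation}
The lower left minors of $g(z)$ are $z_3$, $z_2$ and $-z_1$. Hence
\eqref{eq:norm} implies $z'=z$. Comparing the first three columns of
$b\,g(z)$ and $g(z)\,b'$, one finds that the remaining conditions on
$b=(b_{ij})$ are
\begin{gather*}
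t_2=t_1+z_1b_{13},\qquad t_3=t_2+z_2b_{23},\qquad t_4=t_3+z_3b_{24},\\
b_{12}=-z_2b_{13},\qquad b_{14}=0,\qquad b_{34}=z_2b_{24}.
\end{gather*}
Put $u_1=b_{13}/t_1$, $u_2=b_{23}/t_2$ and $u_3=b_{24}/t_3$. Then $u_j$
has weight $\beta_j$, and $s_j=t_{j+1}/t_j=1+z_ju_j$ is a character.

So the groupoid is $T\ltimes(\GG\times\GG\times\GG)$, where $\GG$ is the
well-known degeneration of $\mathbb G_m$ to $\mathbb G_a$ over the
$z$-line:
$$
\GG=\operatorname{Spec}k[z,u,(1+zu)^{-1}],\qquad u*u'=u+u'+zuu'.
$$
The group $\GG\times\GG\times\GG$ acts trivially on $H^3_{\{0\}}(S,\O)$.
Since $\nu=(p-2,-2,p+1,1)$, it acts on $\LL\otimes k_{-\nu}$ by
$$
\prod_id_i^{\lambda_i}t_i^{-\nu_i}
=t_1^{-p}\,t_2^{p+2}\,t_3^{-p-2}\,t_4^{p}=s_1^p\,s_2^{-2}\,s_3^p .
$$

Consider the Hochschild complex of $\GG$ with coefficients in
$k[z^{\pm1}]/k[z]$, twisted by the character $(1+zu)^c$. Let $C(n,c)$ be
the subcomplex spanned by the cochains $z^{-1-m}f$, where $0\le m\le n$
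and $f$ is a homogeneous polynomial of degree $n-m$ in the group
variables. Taking $T$-invariants above, we obtain
$$
E^*_w=H^*\bigl(C(1,p)\otimes C(p,-2)\otimes C(1,p)\bigr).
$$

The complex $C(n,c)$ is filtered by $m$. Its $m$-th quotient is the part
of polynomial degree $n-m$ in the Hochschild complex of $\mathbb G_a$. In
polynomial degrees less than $p$, the cohomology $H^*(\mathbb G_a,k)$ has
the basis $1\in H^0$, $u\in H^1$, and in polynomial degree $p$ it
contains the non-zero class $u^p$ (\cite{Jantzen}, I.4.27). The
connecting map sends $z^{-1-n}$ to $\pm c\,z^{-n}u$.

For $C(1,p)$ this map is zero, so the cohomology does not vanish. For
$C(p,-2)$ it is invertible, so the quotient by the subcomplex $m=0$ is
acyclic, and the class $z^{-1}u^p$ survives. The K\"unneth formula gives
$E^*_w\ne0$, and Theorem \ref{thm:crit} yields the following.

\begin{proposition}
For $p$ odd, localization fails for the regular weight $(p+1,-1,p,-2)$
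of $GL_4$.
\end{proposition}

\section{Proof of Proposition \ref{prop:delta}}\label{sec:proof}

Represent the source of \eqref{eq:delta} by the bar complex $\PP$, with
$$
\PP_i=\D\otimes\Dist(B)^{\otimes i}\otimes k_\nu ,
$$
and let $\SH_i$ be its homology sheaves. The algebras $\Dist(B)$ and
$R_w=\Gamma(Y_w,\D)$ are graded by the weights of $T$. In this section
$\Hom$ and $\Ext$ over these two algebras are taken in the category of
all graded modules, with maps of degree zero. We first show that
\begin{equation}\label{eq:ext}
\Ext^i_{R_w}(\PP(Y_w),M_w)=\Ext^i_{\Dist(B)}(k_\nu,M_w)=E^i_w .
\end{equation}

The first equality is adjunction. The second depends on the
characteristic being positive. The algebra $\Dist(T)$ is the union of the
distribution algebras of the Frobenius kernels of $T$, each of which is a
product of copies of $k$. So every $\Dist(T)$-module is flat, and
$k_\gamma\Lt_{\Dist(T)}k_\gamma=k$ for each weight $\gamma$. As
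$\Dist(T)$ acts on the weight space $(M_w)_\gamma$ through $\gamma$, we
get
\begin{align*}
\RHom_{\Dist(B)}(\Dist(B)\otimes_{\Dist(T)}k_\gamma,M_w)
&=\RHom_{\Dist(T)}(k_\gamma,(M_w)_\gamma)\\
&=(M_w)_\gamma .
\end{align*}
Therefore $\Ext^*_{\Dist(B)}(k_\nu,M_w)$ can be computed from the
relative bar resolution
$\Dist(B)\otimes_{\Dist(T)}(\Dist(N)^{\otimes\bullet}\otimes k_\nu)$.
This gives the complex
$$
\Hom_T(\Dist(N)^{\otimes\bullet}\otimes k_\nu,M_w).
$$
Only the finitely many weights between $w\cdot\lambda+2\rho$ and $\nu$
contribute, and $\Dist(N)$ is the graded dual of $k[N]$. So this is the
complex $(k[N]^{\otimes\bullet}\otimes M_w\otimes k_{-\nu})^T$, which
computes $E^*_w$. This proves \eqref{eq:ext}.

Next, $B$ acts diagonally on $\PP$, by conjugation on $\D$ and on
$\Dist(B)$. Thus $\SH_i$ is a $B$-equivariant quasi-coherent sheaf. It is
a union of equivariant coherent subsheaves, so its support is a union of
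Schubert varieties.

There are two actions of $\Dist(B)$ on $\PP$: the derivative $\alpha$ of
the action of $B$, and the action $\beta$ through $\D$. They agree on
$\SH_i$. Indeed, if $\sigma$ is the antipode, the operator
$\sum\beta(\sigma h_{(1)})\alpha(h_{(2)})$ is
$$
D\otimes a\otimes v\longmapsto
\sum D\,\sigma(h_{(1)})\otimes\operatorname{ad}(h_{(2)})a\otimes h_{(3)}v .
$$
This formula makes sense for any right $\Dist(B)$-module in place of
$\D$. It defines an endomorphism of the universal homological functor
$\Tor^{\Dist(B)}_*(-,k_\nu)$. On $\Tor_0$ it is multiplication by the
augmentation of $h$, so the same holds in all degrees. This says that
$\alpha=\beta$ on homology.

\begin{lemma}\label{lem:cell}
If $\SH_i|_{Y_w}$ is supported on $C_w$, then the graded $R_w$-module
$\SH_i(Y_w)$ is a direct sum of copies of $M_w$.
\end{lemma}

\begin{proof}
Put $N'=N\cap wN^+w^{-1}$ and $N''=N^+\cap wN^+w^{-1}$. The map
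$(a,b)\mapsto abwB$ identifies $N'\times N''$ with $Y_w$, and
$N'\times\{1\}$ with $C_w$. Trivialize $\LL$ on $Y_w$ by a section
invariant under $wN^+w^{-1}$. Then $R_w=D(N')\otimes D(N'')$, where
$D(-)$ is the ring of differential operators, and
$D(N')=k[N']\otimes\Dist(N')$.

The module $M=\SH_i(Y_w)$ is an $N'$-equivariant $k[N']$-module, so
$M=k[N']\otimes M^{N'}$. Since $\alpha=\beta$, the space $M^{N'}$
consists of the elements killed by the augmentation ideal of
$\Dist(N')\subset R_w$. It is thus a $D(N'')$-module supported at the
origin, and the decomposition is $R_w$-linear.

By Kashiwara's lemma, $M^{N'}$ is a direct sum of copies of the top local
cohomology of $k[N'']$ at the origin. (In coordinates $x_j$ and for
$q=p^r$, the part killed by all $x_j^q$ is a module over the matrix
algebra $\End_k(k[x]/(x_j^q))$. So it is $k[x]/(x_j^q)$ tensored with the
socle, and one lets $r$ grow.)

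Hence $M$ is a direct sum of copies of $M_w$ as an $R_w$-module. On both
modules the weight spaces are the eigenspaces of $\Dist(T)$ acting
through $R_w$, and distinct weights give distinct characters of
$\Dist(T)$. So the isomorphism respects the gradings.
\end{proof}

If \eqref{eq:delta} is an isomorphism and $w\ne1$, then $\PP(Y_w)$ is
acyclic because $o\notin Y_w$. By \eqref{eq:ext} we get $E^*_w=0$.

Conversely, assume that $E^*_w=0$ for all $w\ne1$. The map
$\SH_0\to\delta$ is onto, so some $\SH_i$ is non-zero. Choose $w$ maximal
in the Bruhat order such that $C_w$ lies in the support of some $\SH_i$.
The set $Y_w$ meets only cells $C_y$ with $y\ge w$, so Lemma
\ref{lem:cell} applies to every $\SH_i$. For the least $i$ with
$\SH_i(Y_w)\ne0$, formula \eqref{eq:ext} gives
$$
E^i_w=\Hom_{R_w}(\SH_i(Y_w),M_w)\ne0 .
$$
Hence $w=1$, and $\SH_i=\delta\otimes J_i$ for vector spaces $J_i$ placed
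in weight zero.

Now $M_1=R_1\otimes_{k[Y_1]}k(o)$ is the injective hull of $k(o)$ over
$k[Y_1]$. So $\Ext^j_{R_1}(M_1,M_1)$ is $k$ for $j=0$ and vanishes for
$j>0$. By \eqref{eq:ext} it follows that $E^i_1=J_i^*$. Lemma
\ref{lem:weights} gives $J_0=k$ and $J_i=0$ for $i>0$. Thus
\eqref{eq:delta} is an isomorphism. \qed

\begin{remark}
The groups $E^*_w$ also constrain the cohomology of non-dominant line
bundles. Put $C=\RG(X,\LL_\lambda)$. Serre duality and Frobenius
reciprocity give
$$
\RHom_G(C,C)=\RG(B,C\otimes k_{-\nu})[\dim X].
$$
The Grothendieck--Cousin complex (\cite{Kempf}) represents $C$, with
$M_w$ in degree $\operatorname{codim}C_w$. So $\RHom_G(C,C)=k$ whenever
localization holds, in particular for every separable weight, even if $C$
has cohomology in several degrees.
\end{remark}

\end{document}
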